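\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\mathfrak e}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Stability of the plane Poiseuille flow beyond the $\nu^{1/2}$ threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the transition threshold of the two-dimensional plane Poiseuille flow between no-slip walls, at small viscosity $\nu$. Stability is known for Sobolev perturbations of size $\nu^{2/3}$. Above the size $\nu^{1/2}$, a perturbation creates boundary layers whose shear exceeds that of the flow itself. We prove that the flow is nevertheless asymptotically stable, with inviscid damping and enhanced dissipation, for perturbations of size $\nu^\beta$ with any $\beta>2/5$, provided they have Gevrey regularity in the streamwise variable.
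\end{abstract}

\section{Introduction}
We consider the Navier-Stokes equations in the channel $\Omega=\T\times(-1,1)$, $\T=\R/2\pi\mathbb Z$, near the Poiseuille flow $(1-y^2,0)$. With the mean pressure gradient held fixed, a perturbation $u=(u_1,u_2)$ obeys
\begin{subequations}\label{NS}
\begin{align}
\pa_tu+(1-y^2)\pa_xu-(2yu_2,0)+u\cdot\nabla u+\nabla p&=\nu\Delta u,\qquad \nabla\cdot u=0,\\
u|_{y=\pm1}&=0,\qquad u|_{t=0}=u^0 .
\end{align}
\end{subequations}
Writing $u=(\pa_y\psi,-\pa_x\psi)$ and $\omega=\Delta\psi$, we have
\begin{equation}\label{vort}
\pa_t\omega+(1-y^2)\pa_x\omega+2\pa_x\psi+u\cdot\nabla\omega=\nu\Delta\omega .
\end{equation}
Long waves are linearly unstable \cite{GGN}, but a fixed period excludes them when $\nu$ is small. The {\em transition threshold problem} \cite{BGM} then asks for which exponents $\beta$ the condition $\|u^0\|\le\nu^\beta$ guarantees stability. The answer depends on the norm and on the boundary conditions.

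\medskip\noindent
Much is known for monotone flows. For the Couette flow, the exponent $1/3$ is admissible in Sobolev spaces without walls \cite{MZ} and with Navier-slip walls \cite{WZ}. With no-slip walls, Chen, Li, Wei and Zhang \cite{CLWZ} obtained $1/2$; see \cite{BHILW,LSZ} for other monotone profiles. In finite regularity, this value is tied to an instability of the boundary layer \cite{BGMZ}.

\medskip\noindent
The Poiseuille flow is harder, because \eqref{vort} has a nonlocal term and the shear vanishes at $y=0$. Coti Zelati, Elgindi and Widmayer \cite{CEW} obtained every exponent above $3/4$ on $\T\times\R$. Ding and Lin \cite{DL} reached $2/3$ with Navier-slip walls. Chen, Li, Shen and Zhang \cite{CLSZ} proved $2/3$ for the no-slip problem \eqref{NS}; see also the recent preprints \cite{Chen,Zhang}. For the Kolmogorov flow, which has critical points but no walls, $1/3$ is admissible \cite{CJWZ}. To our knowledge, no exponent below $1/2$ has been obtained for \eqref{NS} in any class of regularity.

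\medskip\noindent
There are good reasons for a barrier at $1/2$. Let $\eps$ be the size of the perturbation. After a time of order one it has a slip velocity of order $\eps$, which is corrected in a layer of width $\sqrt\nu$. The vorticity of this layer is of order $\eps\nu^{-1/2}$. When $\eps\gg\nu^{1/2}$ it dominates the shear of the background, and it has no sign. The same ratio appears in the interior: it measures the effect of the growing gradient $\pa_y\omega$, and the strength of the transport $u_2\pa_y\omega$ relative to the dissipation.

\medskip\noindent
In the layer, the dangerous term loses a tangential derivative. G\'erard-Varet, Masmoudi and Vicol \cite{GMV} overcame such a loss for the hydrostatic Navier-Stokes equations. They split the vorticity into an interior part, on which convexity yields a cancellation, and a boundary layer lift, computed by a Fourier transform in time. The lift is controlled by the interior part, and a decreasing Gevrey radius pays for what remains. We carry this idea over to the threshold problem, and show in Theorem~\ref{main} that the barrier can be crossed.

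\section{Main result and strategy}
We denote by $f_k(y)$ the Fourier coefficients of $f$ in $x$, and set $f_{\neq}=f-f_0$. Let $\bar u(t,y)$ solve $\pa_t\bar u=\nu\pa_y^2\bar u$, with $\bar u|_{y=\pm1}=0$ and $\bar u(0)=u^0_{1,0}$.

\begin{theorem}[\bf Stability for Gevrey perturbations of size $\nu^{2/5+}$]\label{main}
Let $\beta>2/5$, $1\le\gamma\le5/4$ and $\tau^0>0$. There exist $\nu_0,c,C>0$ with the following property. Let $0<\nu\le\nu_0$, and let $u^0$ be real, divergence-free and zero on the walls, with vorticity $\omega^0$ such that
\begin{equation}\label{data}
\eps:=\Big(\sum_{k\in\mathbb Z}e^{2\tau^0|k|^{1/\gamma}}\|\omega^0_k\|_{H^2(-1,1)}^2\Big)^{1/2}\le\nu^\beta .
\end{equation}
Then the solution of \eqref{NS} satisfies, for all $t\ge0$,
\begin{subequations}\label{concl}
\begin{align}
\|u_{\neq}(t)\|_{L^2(\Omega)}&\le C\eps\big(\br t^{-1}+\nu^{1/7}\big)e^{-c\nu^{1/2}t},\\
\|(1-|y|)\,\omega_{\neq}(t)\|_{L^2(\Omega)}&\le C\eps\,e^{-c\nu^{1/2}t},\\
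\|u_{1,0}(t)-\bar u(t)\|_{H^1(-1,1)}&\le C\eps\,\nu^{1/7}.
\end{align}
\end{subequations}
Moreover $\|u_{\neq}\|_{L^2(\R_+\times\Omega)}\le C\eps$, and $u(t)\to0$ in $L^2(\Omega)$ as $t\to\infty$.
\end{theorem}

\noindent We comment on the statement.
\begin{itemize}
\item The point is that $\beta$ may be smaller than $1/2$. We do not claim that $2/5$ or $5/4$ is optimal. The comparison with \cite{MZ,CJWZ} suggests $\beta=1/3$, which we do not reach.
\item Gevrey regularity is required in $x$ only. There is no symmetry assumption, the vorticity need not vanish near the walls or near $y=0$, and the mean flow may be as large as the other modes.
\item The decay rate $\nu^{1/2}$ is the one known for smaller perturbations \cite{CEW,CLSZ}.
\end{itemize}

\step{General strategy of the proof.}
We first subtract an approximate solution. It consists of a linearized Euler solution, damped by an explicit factor, and of a Stokes layer at each wall. The error will have size about $\eps\nu^{3/20}$. As in \cite{GMV}, we write the error vorticity as $z+b$. The interior part $z$ vanishes on the walls, and $b$ is a boundary layer lift. The no-slip condition says that $b$ and $z$ have opposite slip velocities, so $z$ controls $b$, with a gain for each power of the distance to the wall.

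For $z$, the nonlocal term is skew-symmetric because the profile has constant curvature. This is the analogue of the hydrostatic trick. The terms created by the layers lose at most one $x$-derivative, with a coefficient that is small in $L^1_t$, and a decreasing Gevrey radius absorbs them. The radius also absorbs the transport by $u_1$, which the weak dissipation at $y=0$ cannot handle.

Two interior terms remain. The transport in $y$ is treated by integration by parts up to the time $\nu^{-1/10}$, and by inviscid damping afterwards. The term containing the large gradient of the approximate vorticity oscillates in $y$, and we remove it by a normal form.

Several tools are borrowed. The Airy correctors come from \cite{CLWZ}. The use of an approximate solution, with separate arguments for short and long times, follows \cite{WZ}. A radius driven by the solution goes back to Chemin \cite{Chemin}, and the duality argument in Proposition~\ref{linear} to Kato \cite{Kato}. Gevrey regularity was used against weak boundary layers in \cite{TWZ}, and against concave ones in \cite{GVMM}. Resolvent bounds similar to Lemma~\ref{resolvent} are in \cite{DL,CLSZ}; we prove the version that we need. We use two outside results, \eqref{Airy} and \eqref{WZZ}.

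\section{Preliminaries}
\subsection{Norms and notation}
We may assume that $\gamma=5/4$ and $\delta:=\beta-2/5\le1/100$. We set
\[
\lambda=\nu^{1/2},\quad\mu=\nu^{1/3},\quad \kappa=t_0^{-1}=\nu^{1/10},\quad K=\nu^{-3/5},\quad m_k=\min(\br k,K).
\]
A number $0<\theta\ll\delta$ is fixed at the end, and $\nu$ is small in terms of $\theta$, $\beta$, $\tau^0$. We write $a\les b$ if $a\le Cb$ with $C$ independent of $\nu$, time and frequency. We write $a\lea b$ if $a\les\nu^{-C\theta}b$ with an absolute constant $C$. In particular $\log(1/\nu)\lea1$.

The norms $\|\cdot\|$ and $\|\cdot\|_\infty$ are those of $L^2(-1,1)$ and $L^\infty(-1,1)$. On the mode $k$ we have $\nabla=(ik,\pa_y)$, and $\Delta^{-1}$ is the Dirichlet inverse of $\pa_y^2-k^2$. For $k\ne0$, $\|f\|_{-1}=\|\nabla\Delta^{-1}f\|$ is the norm dual to $\|\nabla v\|$ on $H^1_0$. For $k=0$, it is the norm dual to $\|\pa_yv\|$ on $H^1$. We put $d=1-|y|$ and $|f|_\theta=\|d^{1/2+\theta}f\|$.

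Let $k\neq0$. Hardy's inequality gives
\begin{equation}\label{hardy}
\|f\|_{-1}\les|k|^{\alpha-1}\|d^\alpha f\|,\qquad0\le\alpha\le1 .
\end{equation}
The slip velocities of a vorticity $f$ are $h[f]=(h^+,h^-)$, where
\[
h^\pm=\pm\pa_y\Delta^{-1}f(\pm1)=\int_{-1}^1fG^\pm dy,\qquad G^\pm=\frac{\sinh k(1\pm y)}{\sinh2k}.
\]
Thus $|h[f]|\les|k|^{-1/2}\|f\|$, and the no-slip condition reads $h[\omega_k]=0$. The velocity $u^f$ generated by $f$ through $\Delta^{-1}$ satisfies
\begin{equation}\label{BS1}
\|u^f\|_\infty\les\|u^f\|^{1/2}\|f\|^{1/2}\les|k|^{-1/2}\|f\|,\qquad\|u^f_2\|_\infty\les|k|^{1/2}\|u^f\|,\qquad\|\nabla u_2^f\|=|k|\|u^f\|.
\end{equation}
The Green function of $\Delta$ obeys $|\mathcal G(y,y')|\les\min(d,d',|k|^{-1})$ and $|\pa_y\mathcal G|\les\min(1,d'/d)$, where $d'=1-|y'|$. By Cauchy-Schwarz, if $f=z+b$ and $Y=\|z\|+|k|^{1/2}|b|_\theta$, then
\begin{equation}\label{BS2}
d^\theta|u_1^f|\les|k|^{-1/2}Y,\qquad|u_2^f|\les|k|^{1/2}\min(d,|k|^{-1})^{1-\theta}\,Y,\qquad|k|^{1/2}\|u^f\|\les Y .
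\end{equation}

\subsection{A boundary layer lift}
Let $\sigma_\pm=1\mp y$, so that $1-y^2=2\sigma_\pm-\sigma_\pm^2$. For $k\ne0$ define
\[
\mu_k=\max\big((\nu k^2)^{1/3},\nu k^2\big),\qquad\ell_k=(\nu/\mu_k)^{1/2}.
\]
Then $\ell_k\le\min(\mu,|k|^{-1})$, $|k|\ell_k\le\mu_k$ and $|k|\ell_k^3\le\nu$.

We use the Airy integral $\mathsf A(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty\mathrm{Ai}$. There is $\delta_0>0$ such that $\mathsf A$ has no zero in $\{\mathrm{Im}\,\zeta\le\delta_0\}$, and in this half-plane
\begin{equation}\label{Airy}
\mathrm{Re}\,(\mathsf A'/\mathsf A)\le-c\br\zeta^{1/2},\qquad|\mathsf A'/\mathsf A|\le C\br\zeta^{1/2}.
\end{equation}
This is due to Romanov \cite{Rom}; see \cite[Section 8]{CLWZ} and \cite[Lemmas A.1, A.2]{HNZ}.

\begin{lemma}\label{lift}
Let $k\neq0$, and prescribe boundary values at $y=\pm1$ which belong to $H^{1/4}_t$ and vanish for $t<0$. There is $b=b^++b^-\in L^2_tH^1_y$, vanishing for $t<0$, which takes these values and satisfies
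\[
(\pa_t+2ik\sigma_\pm-\nu\Delta)b^\pm=0 .
\]
For an absolute $c_0>0$ and every $0<\alpha\le2$,
\begin{equation}\label{liftest}
\|\sigma_\pm^{1/2+\alpha}b^\pm(t)\|^2\les\ell_k^\alpha\int_0^t(\nu s)^{\alpha/2}e^{-c_0\mu_ks}\,|h[b](t-s)|^2\,\frac{ds}s .
\end{equation}
\end{lemma}
\begin{proof}
By conjugation we may take $k>0$. Let $p$ be the Laplace variable, with $\mathrm{Re}\,p\ge-2c_0\mu_k$, and set
\[
p'=p+\nu k^2,\quad\Lambda=\big((|p'|+\mu_k)/\nu\big)^{1/2},\quad L=(2k/\nu)^{1/3},\quad\zeta=-iLp'/(2k).
\]
For small $c_0$ we have $\mathrm{Im}\,\zeta\le\delta_0$, and $L\br\zeta^{1/2}$ is comparable to $\Lambda$. Also $\Lambda\ge\ell_k^{-1}\ge k$. Let $\Phi(\sigma)=\mathsf A(\zeta+L\sigma)/\mathsf A(\zeta)$ and $W=-\Phi'$, so that $\nu W''=(p'+2ik\sigma)W$. We integrate \eqref{Airy}, using $\int_0^S\br{\zeta+r}^{1/2}dr\gtrsim S(\br\zeta+S)^{1/2}$, and get
\[
|\Phi|\le e^{-c\Lambda\sigma},\qquad|W|+\Lambda^{-1}|W'|\les\Lambda e^{-c\Lambda\sigma},\qquad|W(0)|\gtrsim\Lambda .
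\]
We take $\hat b^\pm=a^\pm W(\sigma_\pm)$. Since $W(2)/W(0)$ is exponentially small, the boundary values determine $a^\pm$. All symbols are holomorphic in $p$, so the Paley-Wiener theorem gives a causal solution in $L^2_tH^1_y$.

The slips are $\hat h=\mathcal Ma$ for a symmetric $2\times2$ matrix $\mathcal M$. Its off-diagonal entry is $O(1/\Lambda)$, because $\sinh k\sigma/\sinh2k\le\sigma/2$. Its diagonal entry is $1+\int_0^2\Phi G'$, with $G(\sigma)=\sinh k(2-\sigma)/\sinh2k$. This equals $1+O(k/\Lambda)$, and its modulus is at least
\[
1-\int_0^2e^{-c\Lambda\sigma}|G'|\,d\sigma=c\Lambda\int_0^2e^{-c\Lambda\sigma}G\,d\sigma\gtrsim1 .
\]
Hence $\mathcal M^{-1}=I+O((\ell_k\Lambda)^{-1})$.

We now compare $\Phi$ with $e^{-\Lambda_0\sigma}$, where $\nu\Lambda_0^2=p'+\mu_k$ and $\mathrm{Re}\,\Lambda_0\gtrsim\Lambda$. Integrating the equation for $W$ from $\sigma$ to $\infty$ shows that $|\Phi''-\Lambda_0^2\Phi|\les\ell_k^{-2}e^{-c\Lambda\sigma}$. As $\Phi(0)=1$, it follows that $|W-\Lambda_0e^{-\Lambda_0\sigma}|\les\ell_k^{-2}\Lambda^{-1}e^{-c\Lambda\sigma}$. Therefore
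\[
\hat b^\pm=\Lambda_0e^{-\Lambda_0\sigma_\pm}\hat h^\pm+\hat r^\pm\cdot\hat h,\qquad\|\sigma_\pm^{1/2+\alpha}\hat r^\pm\|\les(\ell_k\Lambda)^{-1}\Lambda^{-\alpha}.
\]
The first term is the convolution of $h^\pm$ with $-e^{-(\mu_k+\nu k^2)s}\pa_\sigma P$, where
\begin{equation}\label{P}
P(s,\sigma)=\sigma(4\pi\nu s^3)^{-1/2}e^{-\sigma^2/4\nu s},\qquad\|\sigma^{1/2+\alpha}\pa_\sigma P\|\les(\nu s)^{\alpha/2}/s .
\end{equation}
It satisfies \eqref{liftest} by Cauchy-Schwarz. Plancherel on the line $\mathrm{Re}\,p=-2c_0\mu_k$ shows that the causal kernel $r^\pm$ obeys $\int_0^\infty e^{4c_0\mu_ks}\|\sigma_\pm^{1/2+\alpha}r^\pm\|^2ds\les\ell_k^{2\alpha}\mu_k$. We conclude by Cauchy-Schwarz and the inequality $\ell_k^\alpha\mu_ke^{-3c_0\mu_ks}\les(\nu s)^{\alpha/2}/s$.
\end{proof}

\subsection{The linear equation for the interior vorticity}
Let $V=1-y^2+\bar u(t,y)$. By the maximum principle,
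\begin{equation}\label{ubar}
\|\bar u\|_{W^{2,\infty}}\les\eps,\qquad\|\pa_t\bar u\|_\infty\les\nu\eps,\qquad|\bar u|\les\eps d .
\end{equation}
On the mode $k\ne0$ we set $\cL=\pa_t+ik(V+2\Delta^{-1})-\nu\Delta$, and on the zero mode $\cL=\pa_t-\nu\pa_y^2$. The operator $ik(V+2\Delta^{-1})$ is skew-symmetric. For $k\neq0$ and $z\in H^1_0$ we define
\[
\|z\|_\X^2=\nu\|\nabla z\|^2+|k|\|z\|_{-1}^2+\nu^{2\theta}|k|\,|h[z]|^2 ,
\]
and we denote the dual norm by $\|\cdot\|_{\X^*}$. Since $\|z\|^2\le\|\nabla z\|\|z\|_{-1}$,
\begin{equation}\label{ED}
\lambda_k\|z\|^2\les\|z\|_\X^2,\qquad\lambda_k:=(\nu|k|)^{1/2}+\nu k^2\gtrsim\lambda+\nu^{2/3}|k| .
\end{equation}

\begin{lemma}\label{resolvent}
For all $t\geq0$, $c\in\R$, $k\neq0$ and $z\in H^1_0$,
\[
\|z\|_\X\les\|ik(V(t)-c+2\Delta^{-1})z-\nu\Delta z\|_{\X^*}.
\]
\end{lemma}
\noindent The proof is given in Appendix~\ref{app}.

\begin{proposition}\label{linear}
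There is $c_1\in(0,1)$, independent of $\nu$, such that the following holds. Let $k\neq0$, let $n(t)\ge0$ be bounded, and let $z$ vanish on the walls and solve
\[
(\cL+n-c_1\lambda)z=F^0+n^{1/2}F^1+F\qquad\text{on }(t_0,T).
\]
Then
\[
\|z\|_{L^\infty L^2}+\|n^{1/2}z\|_{L^2L^2}+\|z\|_{L^2\X}\les\|z(t_0)\|+\|F^0\|_{L^1L^2}+\|F^1\|_{L^2L^2}+\|F\|_{L^2\X^*}.
\]
\end{proposition}
\begin{proof}
By \eqref{ED} the term $c_1\lambda z$ can be absorbed at the end, so we drop it. Assume first that $z(t_0)$, $F^0$, $F^1$ and $n$ vanish, and extend $F$ by zero. Take a partition of unity $\sum\chi_j^2=1$ in time, with supports of length $M/\lambda$ and $|\chi_j'|\les\lambda/M$. Apply Plancherel and Lemma~\ref{resolvent} to $\chi_jz$, with $V$ frozen on the support of $\chi_j$. By \eqref{ubar} and \eqref{ED}, the additional sources have $\X^*$ norm $\les(M^{-1}+M\eps\lambda\nu^{-2/3})\|z\|_\X$. They are absorbed for a large fixed $M$. By causality,
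\[
\int_{t_0}^{T'}\|z\|_\X^2\,dt\les\int_{t_0}^{T'}\|F\|_{\X^*}^2\,dt\qquad\text{for all }T'.
\]
This inequality remains true if the same nonincreasing weight is inserted on both sides. Applying it to $e^{\int n}z$ with the weight $e^{-2\int n}$, we obtain it for every $n\ge0$. The energy identity then bounds $\|z\|_{L^\infty L^2}$ and $\|n^{1/2}z\|_{L^2L^2}$ as well.

The backward adjoint problem has the same form, so it satisfies the same estimate. By duality, $\|z\|_{L^2\X}$ is also controlled by $z(t_0)$, $F^0$ and $F^1$. A last use of the energy identity completes the proof.
\end{proof}

\section{An approximate solution}
For $k\ne0$, let $\omega^E_k=\Delta\psi_k^E$ solve the linearized Euler equation $\pa_t\omega^E+ik(1-y^2)\omega^E+2ik\psi^E=0$ with datum $\omega_k^0$ and $\psi^E(\pm1)=0$. Its $L^2$ norm is conserved. The decay theorem of Wei, Zhang and Zhao \cite{WZZ} for symmetric flows, whose spectral hypotheses hold for the Poiseuille flow, gives
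\begin{equation}\label{WZZ}
\br t\|\nabla\psi^E_k(t)\|+\br t^2\|\psi_k^E(t)\|\les|k|^C\|\omega^0_k\|_{H^2}.
\end{equation}
We write $V^0=V(0)$ and $V'=\pa_yV^0$, and we set
\[
y_t=\br{\nu t^3}^{-1/2},\qquad\eps_k(t)=\eps\br k^{-10}e^{-\nu^{1/8}m_k-3\lambda t}.
\]

\begin{proposition}\label{approx}
There is a real divergence-free field $u^a$, without zero mode, which vanishes on the walls and equals $u^0_{\neq}$ at $t=0$. Its vorticity is $\omega^a=\omega^I+\omega^B$, with $\omega^I_k=e^{-iktV^0}g_k$. For $0\le n\le2$,
\begin{subequations}
\begin{gather}
\|V'^ng_k\|\lea\eps_ky_t^{n+1},\quad\|V'^ng_k\|_\infty\lea\eps_ky_t^{n+1/2},\quad\|V'^n\pa_yg_k\|\lea\eps_ky_t^n,\quad\|\pa_yg_k\|_{L^1}\lea\eps_ky_t^{1/2},\label{g}\\
|\omega_k^B|+|d\,\pa_y\omega_k^B|\lea\eps_k\br t^{-1}(d+\sqrt\nu)^{-1},\label{B}\\
|u^a_{1,k}|\lea\eps_k\min\Big(1,\frac{d^{1/2+\theta}}{\nu^{1/4}\br t}\Big),\qquad|u^a_{2,k}|\lea\eps_k\min\Big(\frac d{\br t},\ \br t^{-3/2}+\nu^{3/10}\br t^{-1/2}\Big),\label{ua}\\
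\|u^a_k\|\les\eps_k(\br t^{-1}+\nu^{1/7}),\qquad\|d\,\omega^a_k\|\les\eps_k .\label{L2a}
\end{gather}
\end{subequations}
The residual $R=\cL\omega^a+u_2^a\pa_y^2\bar u+u^a\cdot\nabla\omega^a$ is a sum $R^0+R^2+R^3$, where $R^2$ and $R^3$ have no zero mode and, with $\varpi_k=\br k^5e^{\nu^{1/8}m_k+\lambda t}$,
\begin{equation}\label{res}
\|\varpi_kR^0_k\|_{L^1L^2}+\nu^{-1/2}\|\varpi_kR_k^2\|_{L^2H^{-1}}+t_0^{1/2}\|\varpi_kR_k^3\|_{L^2\X^*}\lea\eps\nu^{3/20}.
\end{equation}
\end{proposition}
\begin{proof}
We have $\nu^{1/8}m_k\le\nu^{1/200}\br k^{4/5}$, so \eqref{data} absorbs the factor $e^{\nu^{1/8}m_k}$ and every power of $k$. The construction contains the factor $e^{-5\lambda t}$, which absorbs every power of $\lambda t$. We therefore omit the factor $\eps_k$ and the powers of $k$, and we argue as if $t\les\nu^{-1/2}$. In that range $\eps+\br t^{-1/2}\les y_t$, and $\log(2+t)\lea1$.

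\step{The interior part.} Let $f=e^{ikt(1-y^2)}\omega^E$, so that $\pa_tf=-2ike^{ikt(1-y^2)}\psi^E$. By \eqref{WZZ}, $\|\pa_t\pa_yf\|\les\br t^{-1}$, and so $\|\pa_yf\|\lea1$. For $t\geq1$ and a bump function $\chi$,
\[
\Big|\int f\chi(\sqrt t\,y)\,dy\Big|\le\|\nabla\psi^E\|\,\|\nabla(e^{ikt(1-y^2)}\chi(\sqrt t\,y))\|\les t^{-3/4}.
\]
Together these bounds give the depletion estimate $|f|\lea(|y|+\br t^{-1/2})^{1/2}$. We define
\[
\omega^I=M\omega^E,\qquad M=\exp\big(-ikt\bar u(0,y)-\tfrac43\nu k^2t^3y^2-5\lambda t\big),\qquad g=|M|f .
\]
The Gaussian localizes to $|y|\les y_t$, and $|V'|\les|y|+\eps$. This gives \eqref{g}.

Let $\psi^I=\Delta^{-1}\omega^I$ and $r=\psi^I-M\psi^E$. Then $\Delta r=-2\pa_y(M'\psi^E)+M''\psi^E$. The quantity $\|M'\|_\infty+\|M''\|$ is $\les\mu t$ for $t\le1/\mu$, and $\les y_t^{-3/2}$ for $t\ge1/\mu$. Hence
\[
\|\nabla r\|\les\mu\br t^{-1/2},\qquad\|\nabla\psi^I\|\les\br t^{-1},\qquad\|\psi^I\|_\infty\les\br t^{-3/2}+\mu\br t^{-1/2}.
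\]
By \eqref{BS1}, $\|\pa_y\psi^I\|_\infty\lea(y_t/\br t)^{1/2}\les\min(1,\nu^{-1/6}\br t^{-1})$. On $|y|\ge1/2$ the phase is not stationary. One integration by parts in $\int\omega^Idy$ then gives $|\pa_y\psi^I|\lea\br t^{-1}$ in this region.

In particular $h^I=h[\omega^I]$ satisfies $|h^I|\lea\br t^{-1}$, and $h^I(0)=0$. We also have $|\pa_th^I|\lea\br t^{-1}$. Indeed, $\pa_t\omega^I=-ikV^0\omega^I+e^{-iktV^0}\pa_tg$, where $\|\pa_tg\|\lea\br t^{-1}$. Moreover $|\int V^0G^\pm\Delta\psi^I|\les\|\nabla\psi^I\|$, since $V^0$ vanishes on the walls.

A direct computation gives
\begin{align*}
\cL\omega^I={}&2ikr-\nu\pa_y(e^{-iktV^0}\pa_yg)+i\nu ktV'e^{-iktV^0}\pa_yg\\
&+\big(ik(V-V^0)+\nu k^2t^2(V'^2-4y^2)+i\nu kt\,\pa_yV'+\nu k^2-5\lambda\big)\omega^I .
\end{align*}
The first term is $R^3$, with $L^2\X^*$ norm $\lea\mu$. The second is $R^2$, and it contributes $\nu^{1/4}$ to \eqref{res}. By \eqref{g}, the others have $L^2_y$ norm $\lea(\nu\br t+\lambda)y_t+\eps\br t^{-1}$. The time integral of this is $\lea\nu^{1/6}$.

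\step{The boundary layers.} Let $\vartheta=\nu^{2/5}$. For each wall, define
\[
U(t,\sigma)=\int_0^te^{-\vartheta s}P(s,\sigma)\,h^{I,\pm}(t-s)\,ds ,
\]
with $P$ as in \eqref{P}. Then $(\pa_t+\vartheta-\nu\pa_\sigma^2)U=0$ and $U(t,0)=h^{I,\pm}$. We claim that
\begin{equation}\label{U}
|U|+|\sigma\pa_\sigma U|+|\sigma^2\pa_\sigma^2U|\lea\br t^{-1}e^{-c\sigma/\nu^{3/10}},\qquad|\pa_\sigma U|+|\sigma\pa_\sigma^2U|\lea\nu^{-1/2}\br t^{-1}.
\end{equation}
For $n\le2$, the kernel $e^{-\vartheta s/2}|\sigma^n\pa_\sigma^nP|$ is bounded by $e^{-c\sigma/\nu^{3/10}}$ times a function that is $\les1/s$ and has bounded integral in $s$. This gives the first estimate. For the second, write $\pa_\sigma P=-2\pa_s\Gamma$, with $\Gamma=(4\pi\nu s)^{-1/2}e^{-\sigma^2/4\nu s}$. On $s\ge1$, use $|\pa_s\Gamma|+|\sigma\pa_\sigma\pa_s\Gamma|\les\nu^{-1/2}s^{-3/2}$. On $s\le1$, integrate by parts and use the bound on $\pa_th^I$ and $h^I(0)=0$.

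Let $\chi$ be a cutoff equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. We set
\[
\psi^B=\sum_\pm\chi(\sigma_\pm)\int_0^{\sigma_\pm}U\,d\sigma,\qquad\omega^B=\Delta\psi^B .
\]
Then $\psi^I+\psi^B$ and its gradient vanish on the walls, and we let $u^a$ be the corresponding velocity. Estimates \eqref{B} and \eqref{L2a} follow from \eqref{U}. So does \eqref{ua}, once we note that $|\pa_yu_1^a|\lea\nu^{-1/2}\br t^{-1}$.

The main terms of $\cL\omega^B$ are $-\vartheta\chi\pa_\sigma U$ and $ikV\chi\pa_\sigma U$. Since $|V|\les\sigma$, both have norm $\lea\nu^{3/20}\br t^{-1}$. All the other terms are $\lea\nu^{3/10}\br t^{-1}$.

\step{The quadratic terms.} We have $\|\pa_y\omega^I\|\lea1+ty_t^2$, and $\sum_l\eps_l\eps_{k-l}\les\eps\eps_k$. Hence \eqref{g}--\eqref{ua} bound the $L^1L^2$ norms of $u^a\cdot\nabla\omega^I$, $u^a\cdot\nabla\omega^B$ and $u_2^a\pa_y^2\bar u$ by $\lea\eps^2\nu^{-1/4}\le\eps\nu^{3/20}$.
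\end{proof}

\section{Estimates involving the interior vorticity}
Let $u^e=u-(\bar u,0)-u^a$, with vorticity $\omega^e$. It vanishes on the walls and at $t=0$. For $k\neq0$, let $b_k$ be the lift, given by Lemma~\ref{lift}, of the boundary values of $\omega_k^e$. Let $b_0=0$ and $z=\omega^e-b$. Then
\[
z(0)=0,\qquad z_k|_{y=\pm1}=0\ \text{ and }\ h[b_k]=-h[z_k]\quad(k\ne0),
\]
while $z_0$ satisfies the homogeneous Neumann condition in the weak sense. We write $u^e=u^z+u^b$, with $u^z_0=u^e_0=(\bar u^e,0)$. By \eqref{vort}, $\cL z=-(T_1+\dots+T_8)$, where
\begin{align*}
T_1&=R,&T_2&=\cL b,&T_3&=u^e\cdot\nabla\omega^B,&T_4&=u^a\cdot\nabla b,\\
T_5&=u^a\cdot\nabla z,&T_6&=u^e\cdot\nabla\omega^I+u_2^e\pa_y^2\bar u,&T_7&=u^e\cdot\nabla b+u^b\cdot\nabla z,&T_8&=u^z\cdot\nabla z .
\end{align*}
The Gevrey radius is defined by $\tau(0)=\nu^{1/8}$ and
\begin{equation}\label{tau}
-\dot\tau=\rho:=\rho_0+\nu^{-\delta/4}q,\qquad\rho_0=\nu^{1/8+\delta}\br t^{-1}e^{-\lambda t},\qquad q=1_{t\ge t_0}\sum_{l\ne0}e^{\tau m_l}\|u^z_{1,l}\|_\infty .
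\end{equation}
Since $m_l$ is bounded, this differential equation has a unique solution. We use the weights
\[
A_k(t)=\br{\kappa k}\exp\big(\tau(t)m_k+c_1\lambda(t-t_0)_+1_{k\ne0}\big),\qquad n_k=\rho\,m_k .
\]
We write $[X]_p$ for the norm of a family $X_k(t)$ in $L^p(0,T;\ell^2_k)$. With $Z_k=A_k\|z_k\|$, the energy is
\[
\E=\E(T)=[Z]_\infty+[n^{1/2}Z]_2+\nu^{1/2}\big[A\|\nabla z\|\big]_2+\big[1_{t\ge t_0}1_{k\neq0}A\|z\|_\X\big]_2 .
\]

\begin{proposition}\label{apriori}
Assume that $\tau\ge0$ on $[0,T]$ and that $\E(T)\le\nu^{11/20+\delta/2}$. Then $\tau(T)\ge\tau(0)/2$ and
\begin{equation}\label{goal}
\E\lea\eps\nu^{3/20}+\nu^{\delta/4}\E .
\end{equation}
\end{proposition}

\subsection{The interior vorticity controls the lift}
We set $B_k=A_k|k|^{1/2}|b_k|_\theta$, $Y_k=Z_k+B_k$ and $I_k=A_k|k|^{1/2}\|u^e_k\|$. We also set
\[
N_k=\rho_0m_k+e^{-2\lambda t}\nu k^2 .
\]

\begin{lemma}\label{control}
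For $0<\alpha\le2$,
\begin{subequations}
\begin{gather}
[Y]_\infty+[N^{1/2}Y]_2+\nu^{1/2}[kY]_2+\lambda^{1/2}[1_{k\neq0}Y]_2\les\E,\label{c1}\\
\big[A|k|^{1/2}\ell_k^{-\alpha}\|\sigma_\pm^{1/2+\alpha}b^\pm\|\big]_2\lea t_0^{1/2}\E,\label{c2}\\
[I]_2\les t_0^{1/2}\E,\qquad[1_{t\ge t_0}I]_2\les\E .\label{c3}
\end{gather}
\end{subequations}
\end{lemma}
\begin{proof}
We have $A_k(t)\le e^{\lambda s}A_k(t-s)$ and $\lambda\ll\mu\le\mu_k$. So the weight $A_k$ can be inserted in \eqref{liftest}, at the cost of halving $c_0$. The same is true of any nonincreasing weight. The kernel in \eqref{liftest}, with its prefactor, has integral $\les\ell_k^{2\alpha}$. It is also dominated by an integrable kernel that does not depend on $k$. Since $|k|^{1/2}|h[b_k]|\les\|z_k\|$, this gives \eqref{c1}.

The family $A_k|k|^{1/2}|h[z_k]|$ is controlled by $Z$ for $t\le t_0$, and by the $\X$ norm for $t\geq t_0$. Its $[\,\cdot\,]_2$ norm is therefore $\lea t_0^{1/2}\E$, and \eqref{c2} follows. Finally $\|u^b\|\les\|db\|$. By \eqref{c2}, the lift contributes $\lea\mu^{1/2}t_0^{1/2}\E$ to $[I]_2$, and \eqref{c3} follows.
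\end{proof}

\subsection{Proof of Proposition~\ref{apriori}}
Let $\|F\|_*$ be the infimum of
\[
\big[A\|F^0\|\big]_1+\big[An^{-1/2}\|F^1\|\big]_2+\nu^{-1/2}\big[A\|F^2\|_{-1}\big]_2+\big[(1+t_0^{1/2}1_{t<t_0})A\|F^3\|_{\X^*}\big]_2
\]
over all decompositions $F=F^0+F^1+F^2+F^3$ in which $F^3$ has no zero mode. A source $F$ in the equation for $z$ contributes $\les\|F\|_*$ to $\E$. On $[0,t_0]$ this follows from the energy identity summed over $k$, because $\|z\|_\X^2\les\nu\|\nabla z\|^2+\|z\|^2$. On $[t_0,T]$ it follows from Proposition~\ref{linear} applied to $A_kz_k$, and from the energy identity when $k=0$. We bound every term in this norm, except for one part of $T_5$ and one part of $T_6$.

In all products, $l$ and $j=k-l$ denote the frequencies of the two factors. Since $0\le\tau\le\nu^{1/8}$ and $m_k$ is subadditive,
\begin{equation}\label{A}
A_k\eps_l\les\eps e^{-2\lambda t}\br l^{-9}A_j,\qquad A_k\les w_{lj}A_lA_j,\quad w_{lj}:=\br{\kappa l}^{-1}+\br{\kappa j}^{-1}.
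\end{equation}
By Young's inequality, separating the cases $|l|\le|j|$ and $|l|>|j|$,
\begin{subequations}
\begin{align}
\Big\|\sum_lw_{lj}\,a_la'_j\Big\|_{\ell^2}&\les\kappa^{-1/2}\|a\|_{\ell^2}\|a'\|_{\ell^2},\label{p1}\\
\Big\|\sum_lw_{lj}\big(\br l^{-1/2}+\br j^{-1/2}\big)a_la'_j\Big\|_{\ell^2}&\lea\|a\|_{\ell^2}\|a'\|_{\ell^2}.\label{p2}
\end{align}
\end{subequations}
The role of the decreasing radius is summarized by the implication
\begin{equation}\label{rule}
A_k\|F_k\|\lea\sum_l\br l^{-5}r_jY_j\quad\Longrightarrow\quad\|F\|_*\lea\nu^\delta\E,
\end{equation}
where
\[
r_j=\eps e^{-2\lambda t}\Big(\nu^{-1/4}\br t^{-1}\br j^{1/2}+\min\big(1,\nu^{-1/4}\br t^{-1}\big)\br j\Big).
\]
To prove it, note that $r_j\les\nu^\delta N_j$, using $\rho_0m_j$ for $|j|\le K$ and $\nu j^2$ for $|j|>K$. Moreover $N_j\les\br l^2N_k$. Since $N_k\le n_k+\nu k^2$, we have $\|F\|_*\les[AN^{-1/2}\|F\|]_2$, and we conclude by \eqref{c1}.

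\step{The $T_1$ and $T_2$ bounds.} By \eqref{res}, $\|T_1\|_*\lea\eps\nu^{3/20}$. Next,
\[
T_2=\sum_\pm ik(V-2\sigma_\pm)b^\pm+2ik\Delta^{-1}b,\qquad|V-2\sigma_\pm|\les\sigma_\pm^2+\eps\sigma_\pm .
\]
We treat the sum as $F^2$, using \eqref{hardy}, \eqref{c2} with $\alpha=2$ and $\alpha=3/2$, and $|k|\ell_k^3\le\nu$. The last term has $\X^*$ norm $\les|k|^{1/2}\|db\|$, and we use \eqref{c2} with $\alpha=1/2$. Altogether, $\|T_2\|_*\lea\mu^{1/2}t_0\E=\nu^{1/15}\E$.

\step{The $T_3$ bound.} By \eqref{B}, $\|d^{-\theta}\omega^B_l\|+\|d^{1-\theta}\pa_y\omega_l^B\|\lea\eps_l\nu^{-1/4}\br t^{-1}$. By \eqref{BS2},
\[
A_j|u^e_{1,j}|\les d^{-\theta}Y_j,\qquad A_j|u^e_{2,j}|\les|j|^{1/2}d^{1-\theta}Y_j .
\]
Thus \eqref{rule} applies.

\step{The $T_4$ bound.} Write $T_4=\pa_x(u_1^ab)+\pa_y(u_2^ab)$. By \eqref{ua},
\[
|k|\|u^a_{1,l}b_j\|\lea\eps_l\nu^{-1/4}\br t^{-1}|k|\,|b_j|_\theta ,
\]
so \eqref{rule} applies to the first term. For the second, $\|u^a_{2,l}b_j\|\lea\eps_l\|db_j\|$. By \eqref{c2}, it contributes $\lea\eps\nu^{-1/2}\mu^{1/2}t_0^{1/2}\E=\eps\nu^{-23/60}\E$ as $F^2$.

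\step{The $T_5$ bound.} The term $u_1^a\pa_xz$ is covered by \eqref{ua} and \eqref{rule}. For $t\ge t_0$, \eqref{ua} gives
\[
\big[1_{t\geq t_0}A\|u_2^a\pa_yz\|\big]_1\lea\eps(t_0^{-1}+\nu^{3/10})\nu^{-1/2}\E\les\nu^\delta\E .
\]
For $t\le t_0$ we return to the energy identity. With $\mathbf z=\sum_kA_kz_ke^{ikx}$,
\[
\sum_kA_k^2\,\mathrm{Re}\br{(u_2^a\pa_yz)_k,z_k}=\frac1{4\pi}\int_\Omega\pa_xu_1^a\,\mathbf z^2+\sum_{k,l}A_k(A_k-A_j)\,\mathrm{Re}\br{u^a_{2,l}\pa_yz_j,z_k}.
\]
The time integral of the first term is $\lea\eps\nu^{-1/4}\E^2$. On $[0,t_0]$, the function $k\mapsto\log A_k$ has Lipschitz constant $\les\kappa$. Hence $|A_k-A_j|\eps_l\les\kappa\eps\br l^{-8}A_j$, and the time integral of the commutator is $\lea\kappa\eps\nu^{-1/2}\E^2\le\nu^\delta\E^2$. These terms can be absorbed.

\step{The $T_6$ bound.} Three parts of $T_6$ are estimated directly.
\begin{itemize}
\item By \eqref{g}, $\|d^{-\theta}g_l\|\lea\eps_ly_t$, and $\int y_t\,dt\les\mu^{-1}$. So $u_1^e\pa_x\omega^I$ contributes $\lea\eps\mu^{-1}\E$ as $F^0$.
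\item By \eqref{BS1} and \eqref{c3}, the terms $u_{2,j}^ee^{-iltV^0}\pa_yg_l$ contribute $\lea\eps\lambda^{-1/2}t_0^{1/2}\E=\eps\nu^{-3/10}\E$ as $F^0$.
\item The term $u_2^e\pa_y^2\bar u$ has no zero mode. It obeys the same bound, as $F^0$ before $t_0$ and as $F^3$ after $t_0$, by \eqref{ED}.
\end{itemize}
There remains
\[
S_k=\sum_le^{-iltV^0}V'G_{kl},\qquad G_{kl}=-ilt\,g_l\,u^e_{2,j},\qquad j\neq0 .
\]
On $[0,t_0]$ it contributes $\lea\eps t_0^2\E$ as $F^0$. We have $A_j\|u^e_{2,j}\|\le|j|^{-1/2}I_j$, and $\|ty_t^{3/2}\|_{L^2_t}\lea\nu^{-1/2}$. So for $t\ge t_0$, the modes $|k|>\nu^{-1/5}$ contribute $\lea\eps\nu^{-2/5}\E$ as $F^0$.

For $t\ge t_0$ and $|k|\le\nu^{-1/5}$ we use the oscillation. Let $t_1=\nu^{-1/5}$, and let $v_k=\sum_lv_{kl}$, where
\[
v_{kl}(t)=e^{-iktV^0}\int_{t_0}^te^{-(t-s)/t_1}e^{ijsV^0}V'G_{kl}(s)\,ds .
\]
This function vanishes on the walls and at $t=t_0$, and
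\begin{equation}\label{nf}
\cL v-S=-v/t_1+ik(V-V^0)v+2ik\Delta^{-1}v-\nu\Delta v .
\end{equation}
The terms with a factor $k$ are absent for $k=0$. We apply the linear estimate on $[t_0,T]$ to $z+v$. We must then bound the energy of $v$ and the $\|\cdot\|_*$ norm of \eqref{nf}.

Below we omit a factor $\br l^{-5}$, which makes the sum over $l$ harmless. We also use $A_k(t)\le e^{\lambda(t-s)}A_k(s)$ and $\lambda t_1\ll1$. Let $H(t)=\eps\nu^{-1/3}\br{\mu t}^{-1/2}e^{-\lambda t}$. This function varies slowly on the scale $t_1$, it dominates $\eps ty_te^{-\lambda t}$, and $\|H\|_{L^2}\lea\eps\nu^{-1/2}$. By \eqref{g} and \eqref{BS1},
\begin{gather*}
A_k(\|G\|+\|V'\pa_yG\|)\lea H|j|^{1/2}I_j,\qquad A_k\|\pa_yG\|_{L^1}\lea\eps\nu^{-3/8}|j|^{1/2}I_j,\\
A_k\|V'^2G\|\lea\eps ty_t^{5/2}|j|^{-1/2}I_j .
\end{gather*}
The factor $V'$ compensates for the critical point. Indeed, if $\Phi(\pm1)=0$, an integration by parts gives
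\begin{equation}\label{osc}
\Big|\int_{-1}^1e^{i\xi V^0}V'\Phi\,dy\Big|\les\br\xi^{-1}\|\Phi\|_{W^{1,1}},\qquad\xi\in\R .
\end{equation}

First, let $k\neq0$ and $\|\phi\|_{W^{1,1}}\les1$. Taking $\Phi=G\bar\phi$ in \eqref{osc}, we find
\[
A_k|\br{v_{kl}(t),\phi}|\lea\eps\nu^{-3/8}|j|^{1/2}\int_{t_0}^te^{-(t-s)/2t_1}\br{kt-js}^{-1}I_j(s)\,ds .
\]
The kernel has integral $\lea|j|^{-1}$ in $s$ and $\lea|k|^{-1}$ in $t$. The admissible $\phi$ include $G^\pm$ and the unit ball of $H^1_0$. Schur's test and \eqref{c3} give
\begin{equation}\label{v1}
\big[A|k|^{1/2}(\|v\|_{-1}+|h[v]|)\big]_2\lea\eps\nu^{-3/8}\E .
\end{equation}

Second, expand $\|v_{kl}(t)\|^2$ as a double integral in $(s,s')$. We apply \eqref{osc} with $\xi=j(s-s')$ and $\Phi=V'G(s)\overline{G(s')}$, placing $V'$ on the differentiated factor. Schur's test gives
\[
A_k^2\|v_{kl}(t)\|^2\lea H(t)^2\int_{t_0}^te^{-(t-s)/2t_1}I_j(s)^2\,ds .
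\]
Therefore
\begin{equation}\label{v2}
\big[A\|v\|\big]_\infty\lea\eps\nu^{-1/3}\E,\qquad t_1^{-1}\big[e^{\lambda t/2}A\|v\|\big]_1\lea\eps\nu^{-1/2}t_1^{-1/2}\E=\eps\nu^{-2/5}\E .
\end{equation}
The second bound controls the first two terms of \eqref{nf}, because $|k||V-V^0|\les\nu^{4/5}\eps t\les t_1^{-1}e^{\lambda t/2}$. Since $\int\rho\,dt\le\nu^{1/8}$ and $m_k\les\nu^{-1/5}$, the first bound also gives $[n^{1/2}A\|v\|]_2\lea\eps\nu^{-3/8}\E$.

Third, we differentiate $v_{kl}$ under the integral sign. This produces the terms
\[
(k(t-s)+ls)V'^2G,\qquad\pa_y(V'G),\qquad kV'G .
\]
We have $s^2y_s^{5/2}\les\nu^{-2/3}$ and $|k|\le\nu^{-1/5}$. So, after multiplication by $A_k$, each of them has norm $\lea\eps\nu^{-2/3}I_j$, with a factor $1+(t-s)/t_1$ for the first. By Young's inequality in time,
\begin{equation}\label{v3}
\nu^{1/2}\big[A\|\nabla v\|\big]_2\lea\nu^{1/2}t_1\,\eps\nu^{-2/3}\E=\eps\nu^{-11/30}\E .
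\end{equation}
Estimates \eqref{v1} and \eqref{v3} control the last two terms of \eqref{nf}, and they complete the bound on the energy of $v$. In total, $T_6$ contributes $\lea\eps\nu^{-2/5}\E\le\nu^\delta\E$.

\step{The $T_7$ bound.} We write $T_7=\nabla\cdot(u^eb+u^bz)$ and treat it as $F^2$. By \eqref{BS2},
\[
A_l\|d^\theta u^e_{1,l}\|_\infty\les\br l^{-1/2}Y_l,\qquad A_l\|d^{-1/2-\theta}u^e_{2,l}\|_\infty\les|l|^{2\theta}Y_l,
\]
and $A_l(\|d^\theta u^b_{1,l}\|_\infty+\|u^b_{2,l}\|_\infty)\les|l|^{\theta-1/2}B_l$. For the $x$-derivatives we use \eqref{hardy}, with $\alpha=\frac12+2\theta$ for $u^e_1b$ and with $\alpha=\theta$ for $u_1^bz$. This gives
\[
A_k\|T_{7,k}\|_{-1}\les\sum_lw_{lj}\big(\br l^{-1/2}+\br j^{-1/2}\big)\big(\br l^{2\theta}+\br j^{2\theta}\big)\,Y_lB_j .
\]
Now $\br l^{2\theta}\les\nu^{-2\theta}+\nu^{1/2}|l|$, and likewise for $j$. Each product thus has one factor bounded by $Y$, and one bounded by $\nu^{-2\theta}B$ or $\nu^{1/2}|k|Y$. By \eqref{p2}, \eqref{c1} and \eqref{c2},
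\[
\|T_7\|_*\lea\nu^{-1/2}t_0^{1/2}\E^2=\nu^{-11/20}\E^2\le\nu^{\delta/2}\E .
\]

\step{The $T_8$ bound.} For $t\le t_0$, we use $\|u_l^z\|_\infty\les\br l^{-1/2}\|z_l\|$ and \eqref{p2}. The contribution as $F^0$ is $\lea t_0^{1/2}\nu^{-1/2}\E^2$.

Let now $t\ge t_0$. Since $\|u^z_{2,l}\|_\infty\les\|z_l\|_\X$, \eqref{p1} shows that $u_2^z\pa_yz$ contributes $\les\kappa^{-1/2}\nu^{-1/2}\E^2=\nu^{-11/20}\E^2$. For the terms $ij\,u^z_{1,l}z_j$ there are three cases.

{\em Case $l\ne0$, $|j|\le2|l|$.} By \eqref{BS1} and \eqref{ED},
\[
|j|\,\|u_{1,l}^z\|_\infty\|z_j\|\les|l|^{-1/4}\lambda_l^{-1/4}|j|\lambda_j^{-1/2}\|z_l\|_\X\|z_j\|_\X\les(|l|/\lambda_l)^{3/4}\|z_l\|_\X\|z_j\|_\X .
\]
As $(|l|/\lambda_l)^{3/4}\les\nu^{-1/2}$, the contribution is again $\les\nu^{-11/20}\E^2$.

{\em Case $l\neq0$, $|j|>2|l|$.} Here $|k|$ and $|j|$ are comparable, and $A_k\les e^{\tau m_l}A_j$. The weighted source is therefore bounded by the convolution of $|j|Z_j$ with a sequence whose sum is $q$. The part $|j|\le K$ contributes $\les\sup(q/\rho)\,\E\le\nu^{\delta/4}\E$ as $F^1$. The part $|j|>K$ contributes $\les(\nu K)^{-1}(\sup q)\,\E\lea\nu^{-2/5}\E^2$ as $F^2$.

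{\em Case $l=0$.} By \eqref{ED}, the contribution as $F^3$ is $\les\nu^{-2/3}\sup_t\|\bar u^e\|_\infty\,\E$. We need a better bound than $\E$ on $\bar u^e$. We have $(\pa_t-\nu\pa_y^2)\bar u^e=-(u_2\omega)_0$ with zero data, so
\[
\|\bar u^e(t)\|\le\int_0^T\sum_{l\ne0}\|u_{2,l}\,\omega_{-l}\|\,dt .
\]
We estimate the products as follows.
\begin{itemize}
\item Those containing $u_2^a$ give $\lea\eps^2+\eps\E$, because $|u^a_{2,l}|\lea\eps_ld/\br t$.
\item The product $u_2^e\omega^B$ gives $\lea\eps\E$, by \eqref{BS2} and \eqref{B}.
\item The product $u_2^e\omega^I$ gives $\lea\eps(t_0+\|y_t\|_{L^2_t})\E\les\eps\nu^{-1/6}\E$, by \eqref{c1} and \eqref{c3}.
\item The products $u_2^ez$ and $u^e_2b$ give $\lea t_0^{1/2}\lambda^{-1/2}\E^2=\nu^{-3/10}\E^2$, by Lemma~\ref{control}.
\end{itemize}
Thus $\|\bar u^e\|\lea\nu^{47/60+\delta}$. Since $\|\pa_y\bar u^e\|=\|z_0\|\le\nu^{11/20+\delta/2}$, interpolation yields $\|\bar u^e\|_\infty\lea\nu^{2/3+3\delta/4}$. This case contributes $\lea\nu^{3\delta/4}\E$.

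\step{Conclusion of the proof.} Summing the bounds for $T_1,\dots,T_8$ gives \eqref{goal}. It remains to control the radius. By \eqref{BS1} and Cauchy-Schwarz in $l$,
\[
q\les\kappa^{-1/2}e^{-c_1\lambda(t-t_0)}\Big(\sum_{l\neq0}A_l^2\|u_l^z\|\|z_l\|\Big)^{1/2}.
\]
By \eqref{ED}, the last factor has norm $\les\lambda^{-1/4}\E$ in $L^2(t_0,T)$. Hence $\int_0^Tq\,dt\les\kappa^{-1/2}\lambda^{-3/4}\E=\nu^{-17/40}\E$, and
\[
\int_0^T\rho\,dt\lea\nu^{1/8+\delta}+\nu^{-\delta/4-17/40}\,\nu^{11/20+\delta/2}\les\nu^{1/8+\delta/4}.
\]
For small $\theta$ and $\nu$, this is less than $\tau(0)/2$. \qed

\section{Proof of Theorem~\ref{main}}
System \eqref{NS} has a unique global strong solution. Locally in time, $\omega$ and all its $x$-derivatives belong to $L^2_tH^2\cap H^1_tL^2$. The wall values of $\omega^a_k$ are locally in $H^{1/4}_t$, because $h^I$ is Lipschitz and $h^I(0)=0$. So Lemma~\ref{lift} applies to the wall values of $\omega_k^e$, after a cutoff at a large time; by causality, the cutoff does not affect earlier times. The function $z_k$ and its equation then make sense in $L^2_tH^1_y$ and $L^2_tH^{-1}_y$, and the energy identities are justified. Since $A_k$ grows only linearly in $k$, the function $\E(T)$ is finite and continuous, with $\E(0)=0$.

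We choose $\theta$ so small that all the losses $\nu^{-C\theta}$ above are at most $\nu^{-\delta/8}$, and then we choose $\nu_0$. Under the assumptions of Proposition~\ref{apriori}, we obtain
\[
\E(T)\les\eps\nu^{3/20-\delta/8}\ll\nu^{11/20+\delta/2},\qquad\tau(T)\ge\tau(0)/2 .
\]
By continuity, these bounds hold for all $T$.

Note that $3/20-\delta/8>1/7$. By \eqref{c1} and \eqref{BS2},
\[
\|u^e_{\ne}(t)\|_{L^2(\Omega)}+\|d\,\omega^e_{\neq}(t)\|_{L^2(\Omega)}\les\eps\nu^{1/7}e^{-c_1\lambda t},\qquad\|\bar u^e(t)\|_{H^1}\les\eps\nu^{1/7}.
\]
Together with \eqref{L2a}, this proves \eqref{concl}.

Next, \eqref{c3} gives $\|u^e_{\neq}\|_{L^2(\R_+\times\Omega)}\les t_0^{1/2}\E\les\eps$. The same bound holds for $u^a$, by $\|\nabla\psi^I_k\|\les\eps_k\br t^{-1}$ and \eqref{U}. Finally, $u_{1,0}$ solves the Dirichlet heat equation with the source $-(u_2\omega)_0$, which was shown above to belong to $L^1(\R_+;L^2)$. Hence $u_{1,0}(t)\to0$. \qed

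\appendix
\section{Proof of Lemma~\ref{resolvent}}\label{app}
By conjugation we take $k\ge1$. Let $\eta=\nu/k$ and $W=c-V(t)$. We extend $W$ to $\R$ so that $W''=2+O(\eps)$. Its minimum is attained at a point $y_0=O(\eps)$. We first prove two inequalities.

\begin{lemma}\label{key}
Let $z,\varphi\in H^1_0$ and $J\in H^{-1}$ satisfy
\begin{equation}\label{eqW}
Wz=2\varphi+\eta^{1/2}J .
\end{equation}
Then $\|\nabla\varphi\|\les\e:=\|z-\Delta\varphi\|_{-1}+\|J\|_{-1}+\eta^{1/2}\|\nabla z\|$.
\end{lemma}
\begin{proof}
Put $a=\|\nabla\varphi\|$ and $\varrho=\eta^{1/4}$. If $k\varrho\ge1$, then $\|z\|_{-1}\le\eta^{1/2}\|\nabla z\|$ and we are done. So assume $k\varrho\le1$. For $v\in H^1_0$,
\begin{equation}\label{weak}
|\br{\nabla\varphi,\nabla v}+\br{z,v}|\le\e\|\nabla v\| .
\end{equation}
Let $C_0$ be a large constant, to be fixed in Case 2.

\step{Case 1: $\min W\ge-C_0^2\varrho^2$.} Constants may depend on $C_0$ in this case. If $\min W\ge\varrho^2$, let $\chi=0$. Otherwise, let $\chi$ be a cutoff at scale $\varrho$, equal to $1$ for $|y-y_0|\le2C_0\varrho$ and supported in $\Sigma=\{|y-y_0|\le3C_0\varrho\}$. On the support of $1-\chi$ we have $W\gtrsim\varrho^2$ and $|W'|\les\sqrt W$. We test \eqref{eqW} against $(1-\chi)\varphi/W$ and use \eqref{weak}. With $Q^2=\int(1-\chi)|\varphi|^2/W$, this gives
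\[
a^2+Q^2\les\e\big(a+Q+\varrho^{-1/2}\sup_\Sigma|\varphi|\big)+\varrho\sup_\Sigma|z|\sup_\Sigma|\varphi| .
\]
The terms involving $\Sigma$ are absent when $\chi=0$, and then we are done.

Otherwise, take $R\gg C_0$. On $|y-y_0|\le R\varrho$, the oscillation of $z$ is $\les R^{1/2}\varrho^{-3/2}\e$. Test \eqref{eqW} against $\zeta''((y-y_0)/R\varrho)$, where $\zeta\ge0$ is a bump. The integral of $W$ against this function is comparable to $(R\varrho)^3$, and that of $\varphi$ is $\les(R\varrho)^{3/2}a$. Hence
\[
\sup_\Sigma|z|\les\varrho^{-3/2}(R^{-3/2}a+C_R\e).
\]
Testing against $\zeta((y-y_0)/\varrho)$ then gives $\sup_\Sigma|\varphi|\les\varrho^{1/2}(a+C_R\e)$. For $R$ large, we conclude that $a\les\e$.

\step{Case 2: $\min W<-C_0^2\varrho^2$.} Now $W$ has two roots $y_\pm$, with $2r=y_+-y_-\gtrsim C_0\varrho$, and
\[
W=(y-y_-)(y-y_+)(1+O(\eps)).
\]
Extend $z$ and $\varphi$ by zero. Set
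\[
\ell=(\eta/r)^{1/3},\qquad o=\e+(\ell/r)^{1/2}a ,
\]
so that $\ell/r\les C_0^{-4/3}$ and $k\ell\le1$. Let $\Sigma$ be the $2\ell$-neighbourhood of the roots. We claim that
\begin{equation}\label{layer}
\sup_\Sigma|\varphi|+r\ell\sup_\Sigma|z|\les r^{1/2}o .
\end{equation}
On intervals of length $O(\ell)$, the oscillations of $\varphi$ and $r\ell z$ obey this bound. This proves \eqref{layer} near a root that lies within $4\ell$ of a wall or outside the channel. Near any other root, test \eqref{eqW} against an odd bump at scale $\ell$ to bound $z$, and then against an even bump to bound $\varphi$.

Let $\chi$ be a cutoff supported in $\Sigma$, equal to $1$ within $\ell$ of the roots, and even about each of them. For $v\in H^1_0$, put $\|v\|_r=\|\nabla v\|+r^{-1/2}\max|v(y_\pm)|$. Then
\[
\eta^{1/2}\|\nabla((1-\chi)v/W)\|\les\|v\|_r,\qquad|\br{z,\chi v}|\les o\|v\|_r .
\]
Testing \eqref{eqW} against $(1-\chi)v/W$ and using \eqref{weak}, we get
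\[
\Big|\br{\nabla\varphi,\nabla v}+2\int\frac{(1-\chi)\varphi\bar v}W\Big|\les o\|v\|_r .
\]
Let $\zeta_\pm$ be bumps at scale $r$, even about $y_\pm$, supported within $r/2$ of $y_\pm$, with $\zeta_\pm(y_\pm)=1$. The function $\tilde\varphi=\varphi-\sum\varphi(y_\pm)\zeta_\pm$ vanishes at both roots, and $\|\pa_y(\varphi-\tilde\varphi)\|_{L^2(\R)}\les o$. By symmetry, $|\int(1-\chi)\zeta_\pm/W|\les1/r$. Using \eqref{layer} and the $C^{1/2}$ bounds on $\tilde\varphi$ and $v$, we may replace $(1-\chi)\varphi$ by $\tilde\varphi$:
\begin{equation}\label{form}
\Big|\br{\nabla\varphi,\nabla v}+2\int\frac{\tilde\varphi\bar v}W\Big|\les o\|v\|_r .
\end{equation}
The choice $v=\varphi$ yields
\[
\int_\R\Big(|\pa_y\tilde\varphi|^2+\frac{2|\tilde\varphi|^2}W\Big)dy+k^2\|\varphi\|^2\les o(a+o).
\]
Outside $(y_-,y_+)$ the potential is positive. Inside, let $\varphi_0=(y-y_-)(y_+-y)$, extended by zero. The Dirichlet eigenvalues of $-v''=\Lambda v/\varphi_0$ are $2,6,12,\dots$, and the first eigenfunction is $\varphi_0$. By this gap and Hardy's inequality, there is $\alpha\in\mathbb C$ such that
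\[
\|\pa_y(\tilde\varphi-\alpha\varphi_0)\|_{L^2(\R)}^2+k^2\|\varphi\|^2\les o_1^2:=o(a+o)+\eps a^2 .
\]

We claim that $|\alpha|r^{3/2}\les o_1$. If $kr\ge1/8$, this follows by comparing $L^2$ norms on $(y_-,y_+)$. If $kr\le1/8$, then $\zeta_+$ is supported in the channel, and we take $v=\zeta_+$ in \eqref{form}. This detects the kink of $\varphi_0$:
\[
\int\Big(\varphi_0'\zeta_+'+\frac{2\varphi_0\zeta_+}W\Big)dy=-2r+O(\eps r).
\]
All the other terms are $\les r^{-1/2}o_1$, and the claim follows. Therefore $a\les o_1$. We conclude by taking $C_0$ large and $\eps$ small.
\end{proof}

\begin{lemma}\label{trace}
If $z\in H^1_0$ and $Wz=\Phi+\eta^{1/2}J$, then
\[
|h[z]|\les\log(1/\nu)\,\e',\qquad\e':=\|\Phi\|_\infty+\|J\|_{-1}+\eta^{1/2}\|\nabla z\|+\|z\|_{-1}.
\]
\end{lemma}
\begin{proof}
If $\nu k^2\ge1$, then $|h[z]|\les k^{-3/2}\|\nabla z\|\le\eta^{1/2}\|\nabla z\|$. Otherwise, put $\ell=\eta^{1/3}\le1/k$. We treat $h^+$. Let $\chi_1$ be a cutoff equal to $0$ for $y\le1/2$ and to $1$ for $y\ge3/4$. Then $|\br{z,(1-\chi_1)G^+}|\les\|z\|_{-1}$.

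On $[1/4,1]$, the derivative $W'$ is comparable to $1$. Let $\chi$ be a cutoff at scale $\ell$ that equals $1$ where $|W|\le\ell$ or $y\ge1-\ell$. The function $(1-\chi)\chi_1G^+/W$ has $L^1$ norm $\les\log(1/\nu)$, and its gradient has $L^2$ norm $\les\ell^{-3/2}$. We test the equation against it.

It remains to check that $|z|\les\e'/\ell$ on the support of $\chi\chi_1$. The oscillation of $z$ at scale $\ell$ obeys this bound, and $z(1)=0$. Near the set $|W|\leq\ell$, we also test the equation against a bump on an adjacent interval of length $\ell$ on which $|W|$ is comparable to $\ell$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{resolvent}]
Let $F$ denote the right-hand side, and set $D=k^{-1/2}\|F\|_{\X^*}$ and $X=k^{-1/2}\|z\|_\X$. By the definition of the dual norm, we can write
\[
F/(ik)=f_1+\eta^{1/2}f_2+\nu^\theta(a^+G^++a^-G^-),\qquad f_1\in H^1_0,\quad\|\nabla f_1\|+\|f_2\|_{-1}+|a^\pm|\les D .
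\]
The equation becomes
\[
Wz=2\varphi+\eta^{1/2}J-\nu^\theta(a^+G^++a^-G^-),\qquad\varphi=\Delta^{-1}z-f_1/2,\quad J=i\eta^{1/2}\Delta z-f_2 .
\]
The energy identity gives $\eta\|\nabla z\|^2\les DX$.

Suppose first that $a^\pm=0$. Lemmas~\ref{key} and~\ref{trace} give $X\les D+(DX)^{1/2}$, and hence $X\les D$. The same estimate holds for the adjoint operator, which corresponds to $k\to-k$.

Suppose next that $f_1=f_2=0$. Pair the equation with the solution of the adjoint problem with a source in $H^1_0$. By the previous case, $\|z\|_{-1}\les D$. Lemma~\ref{trace} then gives $X\les D+(DX)^{1/2}$ once more. The general case follows by linearity, since the operator is invertible from $H^1_0$ to $H^{-1}$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BGM} J.~Bedrossian, P.~Germain, and N.~Masmoudi. Stability of the Couette flow at high Reynolds numbers in two dimensions and three dimensions. {\em Bull. Amer. Math. Soc.}, 56, 2019.
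\bibitem{BHILW} J.~Bedrossian, S.~He, S.~Iyer, L.~Li, and F.~Wang. Stability threshold of close-to-Couette shear flows with no-slip boundary conditions in 2D. arXiv:2510.16378.
\bibitem{BGMZ} D.~Bian, E.~Grenier, N.~Masmoudi, and W.~Zhao. Boundary driven instabilities of Couette flows. {\em Comm. Math. Phys.}, 2025.
\bibitem{Chemin} J.-Y.~Chemin. Le syst\`eme de Navier-Stokes incompressible soixante dix ans apr\`es Jean Leray. {\em S\'emin. Congr.}, 9, Soc. Math. France, 2004.
\bibitem{CJWZ} Q.~Chen, H.~Jia, D.~Wei, and Z.~Zhang. Asymptotic stability of the Kolmogorov flows at high Reynolds numbers. Preprint, 2025.
\bibitem{CLSZ} Q.~Chen, H.~Li, S.~Shen, and Z.~Zhang. Asymptotic stability of the symmetric flow via inviscid damping and enhanced dissipation. Preprint, 2025.
\bibitem{CLWZ} Q.~Chen, T.~Li, D.~Wei, and Z.~Zhang. Transition threshold for the 2-D Couette flow in a finite channel. {\em Arch. Ration. Mech. Anal.}, 238, 2020. arXiv:1808.08736.
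\bibitem{Chen} X.~Chen. Stability thresholds for the two-dimensional plane Poiseuille flow. arXiv:2612.05218.
\bibitem{CEW} M.~Coti Zelati, T.~Elgindi, and K.~Widmayer. Enhanced dissipation in the Navier-Stokes equations near the Poiseuille flow. {\em Comm. Math. Phys.}, 378, 2020.
\bibitem{DL} S.~Ding and Z.~Lin. Stability for the 2-D plane Poiseuille flow in finite channel. arXiv:2401.00417.
\bibitem{GVMM} D.~G\'erard-Varet, Y.~Maekawa, and N.~Masmoudi. Optimal Prandtl expansion around a concave boundary layer. {\em Anal. PDE}, 17, 2024.
\bibitem{GMV} D.~G\'erard-Varet, N.~Masmoudi, and V.~Vicol. Well-posedness of the hydrostatic Navier-Stokes equations. {\em Anal. PDE}, 13, 2020.
\bibitem{GGN} E.~Grenier, Y.~Guo, and T.~Nguyen. Spectral instability of general symmetric shear flows in a two-dimensional channel. {\em Adv. Math.}, 292, 2016.
\bibitem{HNZ} S.~He, B.~Niu, and W.~Zhao. Couette flow with Robin boundary condition (I): the viscosity-independent friction. arXiv:2607.17468.
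\bibitem{Kato} T.~Kato. Wave operators and similarity for some non-selfadjoint operators. {\em Math. Ann.}, 162, 1966.
\bibitem{LSZ} Z.~Li, S.~Shen, and Z.~Zhang. Asymptotic stability threshold of the 2-D monotone shear flow with no-slip boundary condition. arXiv:2603.01797.
\bibitem{MZ} N.~Masmoudi and W.~Zhao. Stability threshold of two-dimensional Couette flow in Sobolev spaces. {\em Ann. Inst. H. Poincar\'e C}, 39, 2022.
\bibitem{Rom} V.~A.~Romanov. Stability of plane-parallel Couette flow. {\em Funct. Anal. Appl.}, 7, 1973.
\bibitem{TWZ} T.~Tao, W.~Wang, and Z.~Zhang. Zero-viscosity limit of the Navier-Stokes equations with the Navier friction boundary condition. {\em SIAM J. Math. Anal.}, 52, 2020.
\bibitem{WZ} D.~Wei and Z.~Zhang. Asymptotic stability threshold of the 2-D Couette flow in a finite channel. 2026.
\bibitem{WZZ} D.~Wei, Z.~Zhang, and W.~Zhao. Linear inviscid damping and vorticity depletion for shear flows. {\em Ann. PDE}, 5, 2019.
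\bibitem{Zhang} N.~Zhang. Nonlinear stability of two-dimensional Poiseuille flow via a dilation multiplier. arXiv:2611.28750.
\end{thebibliography}

\end{document}
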